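\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,geometry}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\newtheorem{example}[theorem]{\sc Example}

\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\RP}{{\mathbb{RP}}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\e}{\varepsilon}
\newcommand{\m}{\setminus}

\begin{document}

\title[Sending singularities to infinity]{Sending singularities to infinity: a homotopy principle on real algebraic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a real algebraic version of Gromov's homotopy principle for open invariant differential relations. In dimension at least two, a smooth solution can be approximated by rational solutions without poles if and only if, near infinity, it is formally homotopic to such a solution. In particular, on a compact connected real algebraic manifold, a formal solution yields a rational solution with a single pole. We also show that every connected noncompact real algebraic manifold of dimension at least two carries a polynomial without critical points.
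\end{abstract}
\maketitle

\section{Introduction}\label{s:intro}

The bifurcation values of a polynomial map $F:X\to\bR^p$ have two sources: the critical points of $F$, and its behaviour at infinity. The second source is bounded from above by regularity conditions, such as those of Kurdyka, Orro and Simon \cite{KOS} or of Chen and Tib\u ar \cite{CT}. It may well be the only one. This happens for Broughton's polynomial $x+x^2y$ \cite{Br}, for the mixed polynomial $z_1(1+|z_2|^2+z_1z_2^4)$ of \cite{CT}, and for the non-injective local diffeomorphisms of the plane found by Pinchuk \cite{Pi}, see also \cite{FJ}. We ask how general these examples are: \emph{when can the singularities of an algebraic map be sent to infinity?}

In the smooth category the answer is classical. By Phillips \cite{Ph}, an open manifold with $p$ independent vector fields admits a submersion to $\bR^p$. Gromov \cite{Gr1} extended this to every open differential relation which is invariant under diffeomorphisms. This covers immersions, symplectic and contact forms, and metrics of positive or negative curvature. On Stein manifolds there are holomorphic functions without critical points, by Gunning and Narasimhan \cite{GN} and Forstneri\v c \cite{Fo}. The complex algebraic analogue is false, already for a smooth cubic curve with one point at infinity.

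Let $X$ be a nonsingular real algebraic set. Recall that a function on $X$ is \emph{regular} if it is a quotient of polynomials whose denominator has no zero on $X$. The smooth theory does not pass to regular functions in any direct way. Weierstrass approximation gives no control outside a compact set. The smooth proofs deal with infinity by compressing $X$ into a compact part of itself, whereas $X$ may have no dominant regular self-map other than the identity. Our main result says that the principle survives all the same, and that its only obstruction lies at infinity. The terms are defined in \S\ref{s:prelim}, and limits are taken in the weak $C^\infty$ topology.

\begin{theorem}\label{t:main}
Let $X$ be a nonsingular real algebraic set of dimension $n\ge2$, and let $\cR$ be an open, semi-algebraic, diffeomorphism invariant differential relation of order $r$ on maps $X\to\bR^p$ or on tensor fields. For a smooth solution $s$ of $\cR$ on $X$, the following are equivalent:
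\begin{enumerate}
\item[(a)] $s$ is a limit of regular solutions of $\cR$ on $X$;
\item[(b)] $j^rs$ is homotopic, through formal solutions, to the jet of a regular solution on $X$;
\item[(c)] there is a regular field $s_\infty$ on $X$ such that, outside some compact set, $s_\infty$ solves $\cR$ and $j^rs$ is homotopic to $j^rs_\infty$ through formal solutions.
\end{enumerate}
\end{theorem}

For example, let $X$ be connected and noncompact, and let $F:X\to\bR^p$ be a polynomial map with compact critical locus. Assume that $dF$ extends from a neighbourhood of infinity to a surjective bundle map $TX\to X\times\bR^p$. Then $X$ admits a regular map to $\bR^p$ with no critical point at all, and all its bifurcation values come from infinity.

Condition (c) cannot be omitted: Example \ref{e:obstruction} is a threefold which has smooth submersions to $\bR^2$ but no regular one. It does hold whenever the formal solution extends to a nonsingular compactification. This gives a statement whose hypothesis is purely topological.

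\begin{corollary}\label{c:pole}
Let $M$ be a compact connected nonsingular real algebraic set of dimension $n\ge2$, and let $a\in M$. If $\cR$ has a formal solution on $M$, then it has a regular solution on $M\m\{a\}$.
\end{corollary}

Thus a parallelisable $M$, for instance any algebraic model of the torus, has a rational map to $\bR^n$ which is a local diffeomorphism away from one point. An almost complex $M$ has a rational $2$-form which is symplectic away from one point. Every connected noncompact $X$ carries regular metrics of positive and of negative sectional curvature. These and other consequences are in \S\ref{ss:consequences}.

For functions we obtain more. There is no obstruction at infinity, and no denominator is needed.

\begin{theorem}\label{t:poly}
Every connected noncompact nonsingular real algebraic set $X$ of dimension $n\ge2$ carries a polynomial without critical points. Moreover, every smooth function on $X$ without critical points is a limit of such polynomials.
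\end{theorem}

By Example \ref{e:obstruction}, Theorem \ref{t:poly} does not extend to maps to $\bR^2$. For such maps, and for general relations, we produce regular solutions only. We do not decide when they can be chosen polynomial on a given $X$.

The equivalence of (a) and (b) has the form of the theorem of Bochnak and Kucharz \cite{BK} on maps into homogeneous spaces, where no condition is put on derivatives. We know of no earlier result of this kind for differential relations on arbitrary real algebraic sets. Our proof uses an idea which goes back to Po\'enaru's folding theorem (see \cite{Gr2}): a long deformation of solutions can be carried out by crossing the same collar many times. This idea leads to the folded and wrinkled solutions of \cite{Ca} and \cite{FPT}, which are singular along hypersurfaces. The new device, in \S\ref{s:jump}, is a rational twist which goes back through the collar and is singular only along a sphere of codimension two. We place this sphere at infinity. Theorem \ref{t:poly} is proved independently in \S\ref{s:poly}.

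\section{Invariant relations and rational fields}\label{s:prelim}

We refer to \cite{BCR} for real algebraic geometry. Algebraic sets are always sets of real points.

\subsection{The smooth theory}
Fix a type of tensors, possibly with symmetries, or a finite direct sum of such types. A \emph{field} on an $n$-manifold is a section of the corresponding bundle. Maps to $\bR^p$ are a particular case. Fields pull back under local diffeomorphisms. Over a nonsingular real algebraic set the bundle is generated by its regular sections, so the Weierstrass theorem applies to fields.

\begin{definition}
Let $\cR_0$ be an open semi-algebraic set of $r$-jets of fields at $0\in\bR^n$, invariant under all germs of diffeomorphisms of $(\bR^n,0)$. It defines an open subbundle $\cR$ of the jet bundle of every $n$-manifold, called an \emph{invariant relation}. A \emph{solution} is a smooth field $s$ whose jet $j^rs$ takes values in $\cR$. A \emph{formal solution} is a continuous section of $\cR$. It is \emph{holonomic} where it is the jet of a solution.
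\end{definition}

\begin{theorem}\label{t:gromov} \textup{(Gromov \cite{Gr1}, see \cite[\S 7.2]{EM})}
Let $\cR$ be an invariant relation.
\begin{enumerate}
\item[(a)] On a manifold without compact components, every formal solution is homotopic to a holonomic one.
\item[(b)] Let $A'\subset A$ be compact subpolyhedra of positive codimension in a manifold. A formal solution near $A$ which is holonomic near $A'$ is homotopic near $A$ to a holonomic one, by a homotopy fixed near $A'$.
\item[(c)] The same holds for a path $\sigma_\lambda$, $\lambda\in[0,1]$, of such formal solutions. If $\sigma_0$ and $\sigma_1$ are holonomic near $A$, they can be kept fixed.
\end{enumerate}
\end{theorem}

We also use the \emph{disc theorem} \cite[Ch.~8]{Hir}. In a connected manifold of dimension $\ge2$, finitely many disjoint closed balls can be moved into any nonempty open set by a compactly supported isotopy. If the manifold is oriented, two orientation preserving embeddings of a finite disjoint union of compact convex bodies differ by such an isotopy.

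\subsection{Approximation with prescribed poles}
Let $M$ be a compact nonsingular real algebraic set and let $g\ge0$ be a regular function on $M$. Let $\delta$ be a positive, lower semicontinuous, semi-algebraic function on $\{0<g\le\e\}$. Then
\begin{equation}\label{eq:loj}
\delta\ge c\,g^{\alpha}\qquad\text{for some } c>0 \text{ and some integer } \alpha\ge0 .
\end{equation}
Indeed, the minimum of $\delta$ on $\{g=t\}$ is a positive semi-algebraic function of $t$. We measure jets with a fixed semi-algebraic metric. The next lemma does not need invariance.

\begin{lemma}\label{l:approx}
Let $\cR'$ be an open semi-algebraic subset of the bundle of $r$-jets of fields on $M$. Let $Z$ be the union of disjoint algebraic subsets $Z_1,\dots,Z_k$ of $M$, and let $u$ be a smooth solution of $\cR'$ on $M\m Z$. Assume that near each $Z_i$ it coincides with a rational field which is regular there off $Z_i$. Then $u$ is a limit of regular solutions of $\cR'$ on $M\m Z$.
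\end{lemma}

\begin{proof}
Near $Z_i$ write $u=P_i/q_i$, where $P_i$ and $q_i\ge0$ are regular on $M$, and $q_i$ has no zero in a neighbourhood of $Z_i$ except on $Z_i$. Let $g_i\ge0$ be a regular function with zero set $Z_i$. Put $g=\prod_i g_i$ and $G_i=\prod_{j\ne i}g_j$.

Apply \eqref{eq:loj} to the fibrewise distance from $j^ru$ to the complement of $\cR'$, truncated at $1$. We find $c$ and $\alpha$ such that every field $u'$ with $|j^r(u'-u)|<c\,g^\alpha$ on $M\m Z$ solves $\cR'$ there.

The field
\[
\tilde u=\sum_{i=1}^k\frac{G_i^m}{G_i^m+g_i^m}\cdot\frac{P_i}{q_i+g_i^m}
\]
is regular on $M\m Z$. Near $Z_i$, the difference $u-\tilde u$ is $g_i^m$ times a sum of fractions. Their numerators are regular, and their denominators are products of $q_i$, of $q_i+g_i^m$ and of nonvanishing functions. By \eqref{eq:loj}, $q_i$ is bounded below by a constant times a power of $g_i$.

Fix $r'\ge r$ and put $v=(u-\tilde u)/g^{\alpha+r}$. Near $Z_i$ the derivatives of $v$ of order $\le r'$ are $O(g_i^{m-C})$, where $C$ does not depend on $m$. For large $m$, therefore, $v$ extends by zero to a $C^{r'}$ field on $M$. Let $v'$ be a regular field which is $C^{r'}$-close to $v$, and put $u'=\tilde u+g^{\alpha+r}v'$. Since $u'-u=g^{\alpha+r}(v'-v)$, this is a regular solution on $M\m Z$ which is $C^{r'}$-close to $u$.
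\end{proof}

\section{Removing jumps at infinity}\label{s:jump}

In this section $X$ and $\cR$ are as in Theorem \ref{t:main}, and $s_\infty$ is a regular field on $X$ which solves $\cR$ outside a compact set. Let $K$ be the intersection of $X$ with a large closed ball. Then $K$ is a manifold with boundary and a deformation retract of $X$. The set $X\m K$ has finitely many components, all unbounded, which we call the \emph{ends}.

\subsection{Charts at infinity}\label{ss:charts}
By Hironaka's theorem \cite{Hi} we may write $X=M\m E$, where $M$ is a compact nonsingular real algebraic set and $E$ is a divisor with normal crossings. Each end is adjacent to an open piece of $E$. For each end choose a general point of such a piece, these points being distinct. Choose regular local coordinates $z$ centred there such that $E=\{z_n=0\}$ and the side $z_n>0$ lies in the end. As the point is general, $z_n^ds_\infty$ is regular at it for some $d$.

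We blow up these points, and keep the notations $M$ and $E=M\m X$. The functions $(z_1/z_n,\dots,z_{n-1}/z_n,z_n)$ are coordinates centred at a point of the exceptional divisor $\RP^{n-1}$. Consider a small closed half-ball in these coordinates, on the side $z_n\ge0$. A M\"obius transformation sends it onto
\[
B^+=\{x\in\bR^n\mid |x|\le1,\ x_n\ge0\},
\]
in such a way that the flat face goes to the round face. For each end we thus get coordinates $x$ which are rational on $M$ and regular on a convex open neighbourhood $\Omega$ of $B^+$. We take the sets $\Omega$ disjoint from each other and from $K$. They have the following properties.

\begin{enumerate}
\item[(C1)] $E\cap\Omega=\Omega\cap\{|x|=1\}$, and $\Omega^\circ:=\Omega\cap\{|x|<1\}$ lies in the given end.
\item[(C2)] Every round $(n-2)$-sphere in $E\cap\Omega$ is an algebraic subset of $M$.
\item[(C3)] For every $L$ there is a field $P$, whose coefficients are rational functions of $x$, such that $(s_\infty-P)/(1-|x|^2)^L$ is regular on $\Omega$. The product of $P$ with some power of $1-|x|^2$ is regular on $\Omega$.
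\end{enumerate}
Indeed, the spheres in (C2) are quadrics in $\RP^{n-1}$. For (C3) take $z_n^{-d}$ times a Taylor polynomial of high order of $z_n^ds_\infty$.

Let $h$ be the sum of the squares of a set of generators of the ideal of $E$. On $\Omega$ it is $(1-|x|^2)^2$ times a unit. For an integer $N$, let $\cR'$ consist of all the $r$-jets over $E$, and of the jets $j^ru$ over $X$ for which $j^r(s_\infty+h^Nu)\in\cR$. This set is semi-algebraic. Near $E$, the distance from $j^rs_\infty$ to the complement of $\cR$ is at least $c\,h^\alpha$, by \eqref{eq:loj}. Since $|j^r(h^Nu)|\le Ch^{N-r}|j^ru|$, the set $\cR'$ is \emph{open} as soon as $N>\alpha+r$. We fix such an $N$.

\begin{definition}
Let $O\subset M$ be open. A solution $s$ on $O\m E$ is \emph{admissible on $O$} if $s=s_\infty+h^Nu$ with $u$ smooth on $O$. Then $u$ solves $\cR'$. Let $S\subset E\cap O$ be an algebraic set. An admissible solution on $O\m S$ is \emph{rational along $S$} if, near $S$, the field $u$ is rational, and regular off $S$.
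\end{definition}

We fix $P$ as in (C3), with $L=2N$. In $\Omega$ a solution is then admissible if and only if its difference with $P$ is $(1-|x|^2)^{2N}$ times a smooth field.

Near the flat face of $B^+$ we use coordinates $(y,t)\in\bR^{n-1}\times\bR$, given by the birational change $x=((1-t^2)y,t)$. We have $1-|x|^2=(1-t^2)f$, where
\begin{equation}\label{eq:f}
f=\varrho+t^2|y|^2,\qquad \varrho=1-|y|^2 .
\end{equation}
In these coordinates $E=\{f=0\}$. The flat face and its boundary are
\[
D=\{|y|\le1,\ t=0\},\qquad S=\{|y|=1,\ t=0\}\subset E .
\]
The point of this change is that the solid cylinder $\{|y|\le1\}$ meets $\{f=0\}$ only along $S$.

We may also first compose $x$ with a M\"obius transformation of the unit ball which is close to the identity, and then make the same change. We call all the resulting coordinates $(y,t)$, and their discs $D$, \emph{standard}. Small hyperbolic translations along the $x_n$-axis give pairwise disjoint standard discs.

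\subsection{A rational twist}
We write $\RP^1=\bR\cup\{\infty\}$. The map below sends each line $y=\mathrm{const}$ with $|y|<1$ two extra times around $\RP^1$. It hardly moves the points with $|y|\ge1$.

\begin{lemma}\label{l:twist}
Let $m\ge2$, and let $O$ be a neighbourhood of $D$ in $\bR^n$. There is a local diffeomorphism
\[
\Theta:\bR^n\m S\to\bR^{n-1}\times\RP^1,\qquad\Theta(y,t)=(y,\theta(y,t)),
\]
with the following properties.
\begin{enumerate}
\item[(a)] $\Theta$ is the identity outside a compact subset of $O$. Near $S$ it is rational, and regular off $S$.
\item[(b)] $\Theta$ sends no point of $\{f\ne0\}$ into $\{f=0\}$. Near $\{f=0\}\m S$, the function $\theta-t$ is $f^m$ times a smooth function.
\item[(c)] There is $\delta>0$ such that $\{t^2\le\delta^2\varrho\}\subset O$ and, for $|y|<1$, the function $\theta(y,\cdot)$ is an increasing diffeomorphism from $]\delta\sqrt\varrho,\infty[$ onto $\bR$.
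\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Delta=\delta^2\varrho-t^2$, where $\delta\le1$ is so small that the solid ellipsoid $\{\Delta\ge0\}$ lies in $O$. Let $\chi$ be a smooth function with compact support in $O$, equal to $1$ near this ellipsoid. For small $\eta>0$ set
\[
\theta=t+\eta\,\chi\,\frac{f^m\,t}{\Delta}.
\]
At a zero of $\Delta$ outside $S$ we have $t\ne0$ and $f>0$. So $\theta(y,\cdot)$ has a simple pole there, and $\Theta$ is a local diffeomorphism at such a point.

The function $\Delta$ does not vanish on the compact set $\operatorname{supp}\chi\cap\operatorname{supp}(1-\chi)$, so $\partial_t\theta=1+O(\eta)$ on that set. Where $\chi\equiv1$ and $\Delta\ne0$ we have
\[
\partial_t\theta=1+\eta f^{m-1}\left(\frac{f\,(\delta^2\varrho+t^2)}{\Delta^2}+\frac{2m\,t^2|y|^2}{\Delta}\right).
\]
If $\varrho>0$, then $t^2|y|^2\le f$ and $\delta^2\varrho+t^2\ge\delta^2f>0$. Putting $w=f/|\Delta|$, the bracket is at least $\delta^2w^2-2mw\ge-m^2/\delta^2$. If $\varrho\le0$, then $|\Delta|=\delta^2|\varrho|+t^2$ and $|f|\le C|\Delta|$, so the bracket is bounded. Hence $\partial_t\theta>0$ for small $\eta$, and $\Theta$ is a local diffeomorphism.

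Property (a) is clear. Property (c) holds because $\theta\to-\infty$ as $t$ decreases to $\delta\sqrt\varrho$. For (b), note that $f$ has no zero with $\varrho>0$, and that $\Theta$ preserves $\varrho$. Where $\varrho\le0$ we have $\theta-t=O(\eta|f|^{m-1})$, whence $f\circ\Theta=f\cdot(1+O(\eta))$. Finally, $\Delta$ has no zero on $\{f=0\}\m S$.
\end{proof}

\subsection{Jumps across a standard disc}
In standard coordinates we put $Q_\e=\{|y|<1+\e,\ |t|<\e\}$, for small $\e>0$.

\begin{proposition}\label{p:jump}
Let $s^-$ and $s^+$ be admissible solutions on $Q_\e$ whose difference is supported in $\{|y|\le1-\e,\ t\ge-\e/2\}$. Let $O$ be a neighbourhood of $D$. Then there is an admissible solution on $Q_\e\m S$, rational along $S$, which equals $s^\pm$ on $\{\pm t\ge0\}$ outside a compact subset of $O$.
\end{proposition}

\begin{proof}
\emph{Step 1. A solution on a solid torus.}
Choose $0<\nu<\e$ such that $f>0$ whenever $|y|\le1+\nu$ and $|t|\ge\e/2$. The set
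\[
Z=\{|y|\le1+\nu\}\times\{t\in\RP^1\mid |t|\ge\e/2\}
\]
is a compact cylinder. Its two collars $\e/2\le|t|\le3\e/4$ are disjoint convex bodies in the connected open set $Q_\e\cap\{f>0\}$. By the disc theorem, $Z$ has an embedding into this open set which is the identity on both collars. We extend it by the identity for $|t|\le\e/2$, and get a local diffeomorphism
\[
\iota:T=\{|y|<1+\nu\}\times\RP^1\to Q_\e .
\]
It is the identity on $Q'=\{|y|<1+\nu,\ |t|<3\e/4\}$, and $\iota^{-1}(E)=T\cap\{f=0\}\subset Q'$. The field $\tau=\iota^*s^-$ is a solution on $T\m\{f=0\}$.

\smallskip
\emph{Step 2. Removing the jump.}
We may assume that $O\subset Q'$. Take $\Theta$ from Lemma \ref{l:twist}, with $m$ large. By Lemma \ref{l:twist}(b), $\Theta^*\tau$ is a solution on $Q'\m E$. Near $E\m S$ the map $\Theta$ agrees with the identity modulo $f^m$, while $P$ has a pole of fixed order along $E$. So $\Theta^*P-P$ is divisible there by $f^{2N}$ if $m$ is large, and $f\circ\Theta$ is divisible by $f$. Hence $\Theta^*\tau$ is admissible on $Q'\m S$.

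By Lemma \ref{l:twist}(c), $\Theta$ maps
\[
V=\{(y,t)\in Q'\mid |y|<1,\ t>\delta\sqrt\varrho,\ \theta>-3\e/4\}
\]
diffeomorphically onto $Q'\cap\{|y|<1\}$. Thus $\Theta^*\tau=\Theta^*s^-$ on $V$. Define
\[
\tilde s=\Theta^*s^+\ \text{ on } V,\qquad \tilde s=\Theta^*\tau\ \text{ elsewhere in } Q'\m E.
\]
By the hypothesis on $s^+-s^-$, the support of $\tilde s-\Theta^*\tau$ is a closed subset of $Q'$ contained in $V\cap\{|y|\le1-\e\}$. So $\tilde s$ is an admissible solution on $Q'\m S$. Outside a compact subset of $O$ it equals $s^\pm$ on $\{\pm t\ge0\}$. We extend it by these values to $Q_\e\m S$.

\smallskip
\emph{Step 3. Rationality along $S$.}
Let $T'=\{\,||y|-1|\le\nu/2\}\times\RP^1$. The function $\hat f=f/(1+t^2)$ is regular on $\bR^{n-1}\times\RP^1$. It equals $|y|^2$ at $t=\infty$, so its zeros in $T'$ all lie in $Q'$. Write $P=A/(q\hat f^{\,e})$, where $A$ and $q\ge0$ are regular on $\bR^{n-1}\times\RP^1$ and $q>0$ on $Q'$. For $2l\ge2N+e$ put
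\[
P'=\frac{A}{(q+\hat f^{\,2l})\,\hat f^{\,e}} .
\]
This field is regular on $T'\m\{f=0\}$, and $P-P'$ is divisible by $f^{2N}$ on $Q'$. Hence $\tau=P'+\hat f^{\,2N}v$, with $v$ smooth on the compact set $T'$.

Let $v'$ be a regular field which is $C^r$-close to $v$ on $T'$, and put $\tau'=P'+\hat f^{\,2N}v'$. Then $\tau'$ is a solution on $T'\m\{f=0\}$. This follows from the openness of $\cR'$ near $\{f=0\}$, and from that of $\cR$ elsewhere. As in Step 2, $\Theta^*\tau'$ is admissible off $S$.

Let $\chi_1$ be a smooth function, equal to $1$ near $S$, with compact support in $O\cap\{||y|-1|<\nu/2\}$. Consider
\[
\tilde s+\chi_1\,\Theta^*(\tau'-\tau).
\]
Where $\chi_1\equiv1$ this is the solution $\Theta^*\tau'$. The compact set $\operatorname{supp}\chi_1\cap\operatorname{supp}(1-\chi_1)$ misses $S$, and on it the added term is $h^N$ times a $C^r$-small field. So, if $v'$ is close enough to $v$, we have an admissible solution on $Q_\e\m S$.

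Near $S$, the field $u=(\Theta^*\tau'-s_\infty)/h^N$ is rational. Off $S$ it is smooth, and it is the quotient of a regular field by a power of the local equation $f$ of $E$. It is therefore regular off $S$.
\end{proof}

\section{Proof of Theorem \ref{t:main}, consequences and examples}\label{s:proof}

\subsection{Proof of Theorem \ref{t:main}}
If a regular solution is $C^r$-close to $s$ on $K$, the two jets are homotopic in $\cR$ over $K$. They are then homotopic over $X$, because $K$ is a deformation retract of $X$. So (a) implies (b), and (b) obviously implies (c).

Assume (c), and take $K$ arbitrarily large. We use the notations of \S\ref{s:jump}. The homotopy in (c) gives a formal solution $\sigma$ on $X$ which equals $j^rs$ near $K$ and $j^rs_\infty$ near $E$. We shall turn it into a solution, without changing it near $K$.

\smallskip
\emph{Step 1. Gathering the non-holonomic set.}
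For small $c>0$, the set $W=\{h\ge c\}\m\operatorname{int}K$ is a compact manifold with boundary, and $\sigma$ is holonomic outside a compact subset of its interior. Triangulate $W$, and apply Theorem \ref{t:gromov}(b) to the $(n-1)$-skeleton, relative to $\partial W$. After a homotopy, $\sigma$ is holonomic outside finitely many disjoint closed balls in $X\m K$.

We pull back $\sigma$ by a compactly supported diffeomorphism of $X\m K$. By the disc theorem, we may arrange in this way that all the balls of an end lie in the interior of its half-ball $B^+$. From now on we work in one chart $\Omega$. Let $C$ be the union of the balls in it, and write $\sigma=j^r\hat s$ outside the balls. Note that $\hat s=s_\infty$ near $E$.

\smallskip
\emph{Step 2. A path of solutions along $D$.}
Choose an isotopy $\phi_\lambda$, $\lambda\in[0,1]$, with compact support in $\Omega^\circ$, such that $\phi_0=\mathrm{id}$ and $\phi_1^{-1}(C)\subset\{x_n<0\}$. Then $\phi_1^*\hat s$ is an admissible solution near $B^+$.

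The formal solutions $\phi_\lambda^*\sigma$ are all equal to $j^r\hat s$ near $S$, and they are holonomic near $D$ for $\lambda=0$ and $\lambda=1$. Apply Theorem \ref{t:gromov}(c) to a slightly smaller concentric disc in $D$, relative to its boundary. For some $\e>0$ we get a continuous path of admissible solutions $s_\lambda$ near the closure of $Q_{2\e}$, such that
\[
s_0=\hat s,\qquad s_1=\phi_1^*\hat s,\qquad s_\lambda=\hat s\ \text{ for } |y|\ge1-2\e .
\]
Let $\beta(t)$ be a smooth function, equal to $0$ for $t\le-\e/3$ and to $1$ for $t\ge-\e/4$. Since $\cR$ is open, there is a subdivision $0=\lambda_0<\dots<\lambda_k=1$ for which the fields
\[
s_j^-=s_{\lambda_{j-1}},\qquad s_j^+=s_{\lambda_{j-1}}+\beta(t)\,(s_{\lambda_j}-s_{\lambda_{j-1}}),\qquad j=1,\dots,k,
\]
are admissible solutions on $Q_{2\e}$. The difference $s_j^+-s_j^-$ is supported in $\{|y|\le1-2\e,\ t\ge-\e/3\}$. Each pair $(s_j^-,s_j^+)$ therefore satisfies the hypothesis of Proposition \ref{p:jump} in all standard coordinates which are close enough to the initial ones.

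\smallskip
\emph{Step 3. Removing $k$ jumps.}
Choose disjoint standard discs $D=D_1,D_2,\dots,D_k$, very close to $D$, each lying above the preceding one in $B^+$. Let $S_j=\partial D_j$. Define a discontinuous field as follows. It is $\hat s$ outside $B^+$. Inside $B^+$, it is $s_{\lambda_j}$ between $D_j$ and $D_{j+1}$, and $\phi_1^*\hat s$ above $D_k$.

This field is an admissible solution away from the discs. Near $D_j$ it equals $s_j^-$ on the lower side and $s_j^+$ on the upper side. We apply Proposition \ref{p:jump} in pairwise disjoint neighbourhoods of the discs $D_j$, and we do the same in every end.

Let $Z$ be the union of all the spheres $S_j$. They are disjoint algebraic subsets of $E$, by (C2). We have obtained a solution $s_\infty+h^Nu$ on $X$ which equals $s$ near $K$, is admissible on $M\m Z$, and is rational along each $S_j$. By Lemma \ref{l:approx}, $u$ is a limit of regular solutions $u'$ of $\cR'$ on $M\m Z$. The fields $s_\infty+h^Nu'$ are regular solutions of $\cR$ on $X$, and they approximate $s$ on $K$. This proves (a). \qed

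\begin{remark}
The spheres $S_j$ lie over one point of each end in the initial compactification, and $N$ may be taken arbitrarily large. At all other points at infinity, the regular solutions which we construct agree with $s_\infty$ to any prescribed order. The singularities of $s_\infty$ are thus absorbed at a single point of each end.
\end{remark}

\subsection{Some consequences}\label{ss:consequences}
We always assume $n\ge2$. The following statement contains Corollary \ref{c:pole}.

\begin{corollary}\label{c:extend}
Let $M$ be a compact connected nonsingular real algebraic set, and let $X\ne M$ be a nonempty Zariski open subset. Let $\sigma$ be a formal solution of an invariant relation on $M$. Then $\sigma|_X$ is homotopic to the jet of a regular solution on $X$. Every smooth solution on $X$ in this homotopy class is a limit of regular solutions.
\end{corollary}

\begin{proof}
Recall that Zariski open subsets of $M$ are biregularly isomorphic to real algebraic sets. Let $a\in M\m X$, and let $s_\infty$ be a regular field on $M$ with $j^rs_\infty(a)=\sigma(a)$. Near $a$ it is a solution whose jet is homotopic to $\sigma$. By Theorem \ref{t:gromov}(a), $\sigma$ is homotopic on $M\m\{a\}$ to the jet of a smooth solution. This solution satisfies condition (c) of Theorem \ref{t:main} on $M\m\{a\}$, hence also (b). Restricting to $X$ gives the first claim. The second follows from the implication (b)$\Rightarrow$(a) on $X$.
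\end{proof}

\begin{corollary}
Let $M$ be a compact connected nonsingular real algebraic set, and let $a\in M$.
\begin{enumerate}
\item[(a)] If $M$ has $p$ everywhere independent continuous vector fields, there is a regular submersion $M\m\{a\}\to\bR^p$.
\item[(b)] If $M$ has an almost complex structure, there is a regular $1$-form on $M\m\{a\}$ whose differential is symplectic.
\item[(c)] There are regular Riemannian metrics of positive, and of negative, sectional curvature on $M\m\{a\}$. The same is true on every connected noncompact nonsingular real algebraic set.
\end{enumerate}
\end{corollary}

\begin{proof}
In (a) and (b) the hypothesis provides a formal solution on $M$. In (c), the $2$-jets of metrics with a given $1$-jet and with sectional curvature of a given sign form a nonempty open convex set. So formal solutions always exist. For the last claim, use a nonsingular compactification.
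\end{proof}

As in the smooth theory, these metrics need not be complete.

\begin{corollary}
On $\bR^n$, every smooth solution of an invariant relation is a limit of regular solutions. In particular, $\bR^3$ carries an overtwisted contact form with polynomial coefficients.
\end{corollary}

\begin{proof}
The space $\bR^n$ is contractible, and it is Zariski open in the parallelisable manifold $(\RP^1)^n$, over which the bundle $\cR$ is trivial. So every formal solution on $\bR^n$ extends to $(\RP^1)^n$ up to homotopy, and Corollary \ref{c:extend} applies.

Approximate an overtwisted contact form on $\bR^3$ by a regular contact form. By Gray's stability argument, applied near an overtwisted disc, a close approximation is again overtwisted. Multiplying it by its nowhere vanishing denominator does not change the contact structure.
\end{proof}

\subsection{Examples}

\begin{example}\label{e:obstruction}
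We show that condition (c) can fail for all the smooth solutions at once. Let $M=\RP^2\times S^1$, with the standard circle, and let $X=M\m E$, where
\[
E=\{([x_0:x_1:x_2],e^{i\varphi})\mid x_1=0,\ x_0^2=(2+\cos\varphi)\,x_2^2\}.
\]
The curve $E$ is irreducible, since $2+\cos\varphi$ has simple zeros on the complexified circle. It consists of two circles, each isotopic to $\{\mathrm{pt}\}\times S^1$. So its class in $H_1(M;\bZ/2)$ is zero.

The manifold $X$ is diffeomorphic to the product of $S^1$ with a twice punctured projective plane. The latter has a smooth function without critical points. So $X$ has a smooth submersion to $\bR\times S^1\cong\bR^2\m\{0\}$.

Suppose that $F:X\to\bR^2$ is a regular submersion. Let $\mathbf M$ be the product of the projective plane and the conic, regarded as a smooth projective scheme over $\bR$ with real locus $M$. The forms $dF_1$ and $dF_2$ are defined and independent on an open subscheme $\mathbf U$ containing $X$. So the class $c_2(\Omega^1_{\mathbf M})$ vanishes in the Chow group of $\mathbf U$. By \cite[Prop.~1.8]{Fu}, it is represented by a combination of irreducible curves in $\mathbf M\m\mathbf U$. The real locus of such a curve is contained in $E$, so it is finite or equal to $E$. The real cycle class of $c_2(\Omega^1_{\mathbf M})$ in $H^2(M;\bZ/2)$ is therefore zero. By Borel and Haefliger \cite[\S5]{BH}, this class is $w_2(M)$. But $w_2(\RP^2\times S^1)\ne0$, a contradiction.

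Hence every regular map $X\to\bR^2$ has a critical point. In particular this holds for the polynomial maps on any affine model of $X$.
\end{example}

\begin{example}
The hypothesis $n\ge2$ is needed in Theorem \ref{t:main}. On $X=\bR$ consider the relation $|s|<1$, $s'\ne0$. The solution $\frac12\arctan x$ satisfies (c), with $s_\infty=-x/(1+x^2)$. There is no regular solution, since a bounded rational function has the same limit at $+\infty$ and at $-\infty$.
\end{example}

\section{Polynomials without critical points}\label{s:poly}

Let $X$ be as in Theorem \ref{t:poly}, and let $K$ and the ends be as in \S\ref{s:jump}. The denominators used so far are no longer available. Instead, we embed $X$ by polynomials which stay bounded in a thin horn inside each end, and we move the critical points to the tips of these horns. Rings of polynomials which are bounded on a semi-algebraic set were studied by Plaumann and Scheiderer \cite{PS}. Our last step, which adds a high power of a distance function, is a classical device, cf.\ \cite{Sh}.

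\subsection{A partial compactification by polynomials}

\begin{proposition}\label{p:horn}
There is a polynomial map $\iota:X\to\bR^d$ which is a diffeomorphism onto a locally closed submanifold and has the following property. Put $Y=\overline{\iota(X)}$ and $Y_\infty=Y\m\iota(X)$. The closure of the image of each end contains a point of $Y_\infty$ near which $Y$ is a smooth $n$-dimensional submanifold and $Y_\infty$ is a smooth hypersurface of $Y$.
\end{proposition}

\begin{proof}
Write $X=M\m E$, with $M$ compact and nonsingular and $E$ a divisor with normal crossings. In this proof $x$ and $\xi$ denote the coordinates of the Euclidean spaces containing $X$ and $M$, respectively. Choose distinct nonsingular points $p_0,p_1,\dots,p_l$ of $E$ such that, for $i\ge1$, one side of $E$ at $p_i$ lies in the $i$-th end.

By Bertini's theorem there is an irreducible real curve $C\subset M$ through these points, which is nonsingular and transversal to $E$ at each of them. Choose regular functions $\tau$ and $\eta=(\eta_1,\dots,\eta_{n-1})$ on $M$ which are local coordinates at every $p_i$, with $E=\{\tau=0\}$ and $C=\{\eta=0\}$ near $p_i$. We need two facts.

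\smallskip
(i) \emph{For any integers $\nu_1,\dots,\nu_l$, some polynomial in $x$ restricts on $C$ to $\tau^{\nu_i}(1+O(\tau))$ at each $p_i$, $i\ge1$.}

Indeed, let $A$ be the ring of restrictions of polynomials to $C$. Its normalisation $\tilde A$ consists of the rational functions on $C$ which have poles only at the poles of $x|_C$. These poles include $p_0,\dots,p_l$, because $X$ is closed in its ambient space. The conductor is a nonzero ideal of $\tilde A$ contained in $A$. Allow a pole of high order at $p_0$. The Riemann--Roch theorem then gives an element of the conductor with any prescribed leading terms at $p_1,\dots,p_l$.

\smallskip
For $i\ge1$ and an integer $k$, let $\beta_i(\tau,u)$ be the point near $p_i$ with coordinates $(\tau,\eta)=(\tau,\tau^ku)$. Here $(\tau,u)\in\bR\times\bR^{n-1}$ is small and $\tau\ne0$.

\smallskip
(ii) \emph{If a polynomial $F$ is bounded on $C$ near $p_i$, then for all large $k$ the function $F\circ\beta_i$ extends analytically to a neighbourhood of the origin. Its value on $\{\tau=0\}$ is $F|_C(p_i)$.}

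Indeed, write $F=F_1/F_2$, where $F_1$ and $F_2$ are regular on $M$ and $F_2$ has no zero on $X$. We have $F_j\circ\beta_i\equiv F_j|_C$ modulo $\tau^k$. It suffices to take $k$ larger than the order of $F_2|_C$ at $p_i$.

\smallskip
By (i), choose polynomials $v$ and $w$ whose leading terms on $C$ are $\tau$ and $\tau^{-1}$ at each of $p_1,\dots,p_l$. The polynomial
\[
b=v^2+(1-vw)^2
\]
is positive everywhere, and it tends to $0$ along $C$ at these points. Next, clear the denominators of the regular functions $\xi,\tau,\eta$ on $X$, and use (i) again. We get a polynomial $Q$ such that $Q\xi$, $Q\tau$ and $Q\eta$ are polynomials on $X$, and $Q|_C$ has a finite nonzero value at each $p_i$, $i\ge1$. Set
\[
\iota=\big(b^m,\ b^mx,\ Q,\ Q\xi,\ Q\tau,\ wQ\tau,\ w^kQ\eta\big).
\]
Here $m\ge1$ is so large that $b^mx$ is bounded on $C$ near $p_1,\dots,p_l$. Then $k$ is chosen so that (ii) applies to all the components except the last group. For that group we have
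\[
(w^kQ\eta)\circ\beta_i=\Big(\frac{wQ\tau}{Q}\Big)^{k}Q\,u,
\]
which is analytic too. So $\iota\circ\beta_i$ extends analytically to a neighbourhood of the origin. Let $e_i$ be its value at the origin.

The components $b^m$ and $b^mx$ show that $\iota$ embeds $X$ as a closed submanifold of the open half-space where the first coordinate is positive. The image of $\{\tau=0\}$ under $\iota\circ\beta_i$ has first coordinate zero, so it lies in $Y_\infty$.

The components $Q$ and $wQ\tau$ do not vanish at $e_i$. The identities
\[
\xi=\frac{Q\xi}{Q},\qquad \tau=\frac{Q\tau}{Q},\qquad \frac{\eta}{\tau^k}=\frac{Q^{k-1}\,(w^kQ\eta)}{(wQ\tau)^k}
\]
express $\xi$, $\tau$ and $u$ as rational functions of the components of $\iota$ which are regular at $e_i$. So $\iota\circ\beta_i$ has a smooth left inverse, and it is an embedding near the origin. Moreover, if $\iota(x)$ is close to $e_i$, then $x$ is close to $p_i$ in $M$ and $u(x)$ is small, so that $x$ lies in the image of $\beta_i$. Hence $Y$ coincides near $e_i$ with the image of this embedding, and $Y_\infty$ corresponds to $\{\tau=0\}$. Finally, $e_i$ is in the closure of the image of the $i$-th end, by the choice of $p_i$.
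\end{proof}

\subsection{Proof of Theorem \ref{t:poly}}
Smooth functions without critical points exist on $X$, by Theorem \ref{t:gromov}(a). So it is enough to approximate such a function $g$ on $K$. We identify $X$ with $\iota(X)\subset\bR^d$. Polynomials on $\bR^d$ restrict to polynomials on the original $X$. Let $X'$ be the union of $X$ with small open neighbourhoods of the points $e_i$ in $Y$. It is a smooth manifold, open in $Y$, and every component of $X'\m K$ contains infinitely many points of $Y_\infty$.

Let $\Lambda\subset\bR^d\times\bR^d$ be the closure of the normal bundle of $X$. For a smooth function $G$ on $\bR^d$, call a point $y\in Y$ \emph{bad} if $(y,\nabla G(y))\in\Lambda$. The bad points form a closed set, and those in $X'$ are the critical points of $G|_{X'}$. Having no bad point on a given compact set is a $C^1$-open condition.

The normal bundle of $X$ is semi-algebraic of dimension $d$. So its frontier, which is the part of $\Lambda$ over $Y_\infty$, has dimension less than $d$. By Sard's theorem, after adding a generic linear function to $G$ there is no bad point on $Y_\infty$, and the restriction to $X$ is a Morse function.

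We apply this to $|y|^2$. We obtain a function $\rho=|y-y_0|^2$ with finitely many bad points. Let $R$ be so large that these points and $K$ lie in $\{\rho<R\}$. Write $\nabla_X$ for the gradient along $X$. By the definition of $\Lambda$, the function $|\nabla_X\rho|$ has a positive lower bound on every bounded subset of $X\cap\{\rho\ge R\}$. Since it is semi-algebraic, there are $c,\alpha>0$ such that
\begin{equation}\label{eq:rho}
|\nabla_X\rho|\ge c\,\rho^{-\alpha}\qquad\text{on } X\cap\{\rho\ge R\}.
\end{equation}

\smallskip
\emph{Step 1. Moving the critical points out of $X$.}
Choose a smooth function $G$ on $\bR^d$ which restricts to $g$ near $K$ and equals $\rho$ on $\{\rho\ge R\}$. Add to it a small generic linear function, multiplied by a fixed compactly supported function equal to $1$ near $\{\rho\le R\}$. The bad set is now a compact set of nondegenerate critical points in $X\m K$, so it is finite.

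Some compactly supported diffeomorphism $\phi$ of $X'\m K$ moves this finite set into $Y_\infty$. Using a tubular neighbourhood of $X'$, we modify $G$ in a small compact neighbourhood of the support of $\phi$, disjoint from $K$ and from $Y\m X'$, so that its restriction to $X'$ becomes $G\circ\phi^{-1}$. The bad set is then a finite set $\Gamma\subset X'\cap Y_\infty$ of nondegenerate critical points of $G|_{X'}$. We increase $R$ so that $\Gamma\subset\{\rho<R\}$ and again $G=\rho$ on $\{\rho\ge R\}$.

\smallskip
\emph{Step 2. Polynomial approximation.}
Let $H$ be a polynomial which approximates $G$ on $\{\rho\le3R\}$, together with as many derivatives as we wish (at least two), and has the same gradient as $G$ at the points of $\Gamma$. Put
\[
F_j=H+(\rho/2R)^j-\ell_j ,
\]
where $\ell_j$ is a polynomial with the same gradient as $(\rho/2R)^j$ at the points of $\Gamma$. These gradients tend to zero, so we may take the $\ell_j$ of bounded degree, with coefficients tending to zero. We claim that $F_j|_X$ has no critical point for large $j$.

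On $\{\rho\le R\}$, the polynomial $F_j$ is $C^2$-close to $G$. It has exactly one bad point near each point of $\Gamma$, and none elsewhere. The points of $\Gamma$ are themselves bad for $F_j$. So they are its only bad points in this region, and they do not belong to $X$.

On $X\cap\{R\le\rho\le3R\}$, the vector $\nabla_X(H-\ell_j)$ is close to $\nabla_X\rho$, and $\nabla_X(\rho/2R)^j$ is a positive multiple of $\nabla_X\rho$. By \eqref{eq:rho}, $\langle\nabla_XF_j,\nabla_X\rho\rangle>0$.

On $X\cap\{\rho\ge3R\}$ we have $|\nabla(H-\ell_j)|\le C\rho^{\gamma}$, with $C$ and $\gamma$ independent of $j$. On the other hand, \eqref{eq:rho} gives
\[
\big|\nabla_X(\rho/2R)^j\big|\ge\frac{c\,j}{2R}\Big(\frac{\rho}{2R}\Big)^{j-1}\rho^{-\alpha}.
\]
For large $j$ the right-hand side exceeds $C\rho^\gamma$ for all $\rho\ge3R$. This proves the claim. As $F_j$ approximates $g$ on $K$, the proof is complete. \qed

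\end{document}
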